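\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\FSW}{\mathrm{FSW}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}

\title{Exotic spanning solid tori for unlinks of tori in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The unknotted torus in $S^4$ bounds infinitely many solid tori that are topologically isotopic but pairwise not smoothly isotopic. Every unlink of two or more tori has infinitely many exotic Brunnian collections of spanning solid tori, and infinitely many exotic splitting spheres.
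\end{abstract}

\section{Introduction}\label{sec:intro}

Let $U_m=T_1\sqcup\dots\sqcup T_m\subset S^4$ be the unlink of $m$ tori. A \emph{collection of spanning solid tori} for $U_m$ is a smoothly embedded union of $m$ disjoint solid tori with boundary $U_m$. By definition the unlink comes with one such collection,
$$
H^{\mathrm{std}}=H_1\sqcup\dots\sqcup H_m,\qquad \partial H_i=T_i .
$$
We write $Y_m$ for the exterior of $U_m$. For $m\ge2$, we let $\Sigma^{\mathrm{std}}\subset Y_m$ be the boundary of a $4$-ball which contains $H_1$ and misses the other $H_i$.

We call two submanifolds \emph{topologically isotopic} if they are related by an isotopy of homeomorphisms of $S^4$ that fixes a neighbourhood of $U_m$ pointwise. We call them \emph{smoothly isotopic} if they are related by a smooth ambient isotopy that preserves $U_m$ as a set. A family is \textbf{exotic} if its members are topologically isotopic and no two are smoothly isotopic.

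Budney and Gabai \cite{BG} found knotted $3$-balls in $S^4$ and conjectured that knotted handlebodies exist in every genus. This was proved by Hughes, Kim and Miller \cite{HKM} in genus at least two, and by Kim, Nahm and Tatsuoka \cite{KNT2} for solid tori. Brunnian collections were constructed in \cite{Niu,KNT1,KNT2}, and knotted splitting spheres in \cite{HKM2,Tat,KNT2}. The obstructions used in these papers are of a topological nature (cf.\ \cite{BG2}), and they leave open whether a handlebody or a splitting sphere in $S^4$ can be knotted smoothly but not topologically. Exotic embeddings of closed $3$-manifolds are known in other settings \cite{IKMT,KMT,AR}. Kang, Park and Taniguchi \cite{KPT} recently found an exotic diffeomorphism of $S^4$, but it can be supported in a small ball and so does not change any spanning handlebody.

We answer the question for solid tori and for splitting spheres. As Niu \cite{Niu} does for Brunnian $3$-disks, we move the standard collection by diffeomorphisms of the exterior. Where Niu uses the $W_3$ invariant, we use a homomorphism
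$$
\Theta\colon\pi_0\Diff(Y_m,\partial)\to\F[H_2(Y_m)]
$$
assembled from Ruberman's one-parameter Seiberg--Witten invariants \cite{Rub1,Rub2}. We prove the following.

\begin{theoremL}\label{thm:A}
For every $m\ge1$ there are diffeomorphisms $g_k\in\Diff(Y_m,\partial)$, indexed by an infinite set of positive integers $k$, which are topologically isotopic to the identity relative to the boundary and have pairwise distinct invariants $\Theta(g_k)$. In particular, the kernel of
$\pi_0\Diff(Y_m,\partial)\to\pi_0\Homeo(Y_m,\partial)$
is not finitely generated.
\end{theoremL}

\begin{theoremL}\label{thm:B}
For every $m\ge1$, the collections of spanning solid tori $g_k(H^{\mathrm{std}})$ form an infinite exotic family. For $m\ge2$ these collections are Brunnian, and the splitting spheres $g_k(\Sigma^{\mathrm{std}})$ also form an infinite exotic family.
\end{theoremL}

Here \textbf{Brunnian} means that when any one solid torus is deleted together with its boundary, the others become smoothly isotopic to the standard ones, relative to the boundary. The case $m=1$ says that the unknotted torus bounds infinitely many exotic solid tori.

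\begin{remark}
The argument uses the fact that $\partial Y_m$ consists of $3$-tori. It does not decide whether there are exotic $3$-balls, or exotic handlebodies of genus at least two, in $S^4$.
\end{remark}

\medskip
Section~\ref{sec:setup} defines $\Theta$ and shows that it vanishes on diffeomorphisms which preserve a standard solid torus or splitting sphere. Section~\ref{sec:seed} constructs one diffeomorphism of $Y_1$ with $\Theta\ne0$. Section~\ref{sec:sat} gives embeddings $Y_1\to Y_m$ which are trivial on $\pi_1$ but do not kill $\Theta$. Iterating them produces a simply connected open manifold, and Section~\ref{sec:top} proves the topological isotopy theorem that we need there. Theorems~\ref{thm:A} and~\ref{thm:B} are deduced in Sections~\ref{sec:A} and~\ref{sec:B}.

\section{From spanning solid tori to essential $2$-spheres}\label{sec:setup}

Write $E_L$ for the exterior of a link $L\subset S^3$. Let $C=C_1\cup\dots\cup C_m$ be an unlink, with meridians $\mu_i$, longitudes $\lambda_i$ and disjoint spanning disks $D_i$. Let $\sigma=S^1\times\{pt\}\subset S^1\times S^3$, where $pt$ misses the disks. The circle $\sigma$ has two framings, the product framing and the \emph{twisted} one. Surgery on $\sigma$ with the twisted framing gives $S^4$, and we take as our model
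$$
T_i=S^1\times C_i,\qquad H_i=S^1\times D_i,\qquad Y_m=(S^1\times E_C)_\sigma,\qquad P\coloneqq Y_1 .
$$
A subscript circle or sphere always denotes surgery. The group $H_2(Y_m)$ is free on the classes of the boundary tori
$$
t_i=[S^1\times\mu_i],\qquad z_i=[\{pt\}\times\partial\nu C_i],
$$
the latter oriented as the boundary of $E_C$. Its intersection form is zero. We write $H_2$ multiplicatively inside group rings, and put $z=z_1\cdots z_m$. For $m=1$ we put $t=t_1$.

Let $\Omega$ be the exterior of a regular fibre $F$ in an elliptic $K3$ surface with a section. It is simply connected, so $H_2(\partial\Omega)\to H_2(\Omega)$ is injective. Define
$$
X_m=Y_m\cup\Omega\cup\dots\cup\Omega
$$
by gluing $S^1\times\mu_i$ to a fibre and $\lambda_i$ to a meridian of $F$. Then $X_m$ is simply connected, with $\chi=24m+2$, signature $-16m$ and $b^+=4m$. Every class in $H_2(Y_m,\partial)$ can be capped off in the copies of $\Omega$, so $H_2(Y_m)$ is a direct summand of $H_2(X_m)$.

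The spin structure of $K3$ is non-bounding on both circle factors of $F$ and bounding on its meridian. It therefore extends over $S^1\times E_C$, and over the twisted surgery on $\sigma$. Thus $X_m$ is spin.

Let $X$ be closed, oriented and simply connected with $b^+\ge3$, and let $\s$ be a spin$^c$ structure of formal dimension $-1$. Suppose that a diffeomorphism $g$ preserves the orientation and $\s$. Join a generic pair (metric, perturbation) to its pullback under $g$ by a generic path, and let
$$
\FSW(g,\s)\in\F
$$
be the number of solutions of the Seiberg--Witten equations along the path. This is an isotopy invariant, it is additive under composition, and for fixed $g$ it is non-zero for only finitely many $\s$ \cite{Rub1,Rub2}.

For $x\in H_2(Y_m)$, let $\s_x$ be the spin$^c$ structure on $X_m$ whose first Chern class is dual to $2x$. It has formal dimension $-1$. Every $g\in\Diff(Y_m,\partial)$, extended by the identity, preserves $\s_x$, because $x$ comes from the boundary. We define the homomorphism
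$$
\Theta(g)=\sum_{x\in H_2(Y_m)}\FSW(g,\s_x)\,x\ \in\ \F[H_2(Y_m)].
$$

The next lemma is a one-parameter form of a standard vanishing theorem. Diffeomorphisms obtained by pushing a surgery circle preserve its belt sphere, so the lemma applies to them whenever this sphere is essential.

\begin{lemma}\label{lem:vanish}
Let $X$, $\s$ and $g$ be as above. Let $S\subset X$ be an oriented embedded $2$-sphere with $S\cdot S=0$ and $[S]\neq0$. If $g(S)$ is isotopic to $S$ as an oriented surface, then $\FSW(g,\s)=0$.
\end{lemma}

\begin{proof}
Both $\Diff^+(S^2)$ and $\mathrm{Map}(S^2,SO(2))$ are connected, so we may assume that $g$ is the identity on $\nu S=S^2\times D^2$. Since $[S]\ne0$, there is a closed $2$-form $\omega$ equal to $\varepsilon\,\mathrm{vol}_{S^2}$ on $\nu S$, with $\varepsilon>0$ small. Use a path of metrics which is constant on $\nu S$ and contains a product neck $[-R,R]\times S^1\times S^2$ there, with $S^2$ round. Perturb by the self-dual parts of the closed forms $(1-u)\omega+u\,g^*\omega$, for $0\le u\le1$.

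The perturbed energy of a solution on the neck is bounded independently of $R$ and $u$. If solutions existed for arbitrarily large $R$, we would obtain a solution of the $3$-dimensional equations on $S^1\times S^2$ perturbed by $\varepsilon\,\mathrm{vol}_{S^2}$. For small $\varepsilon$ its spinor vanishes by the Weitzenb\"ock formula. Its curvature is then a small non-zero multiple of $\mathrm{vol}_{S^2}$, which contradicts the integrality of $c_1$.
\end{proof}

\begin{proposition}\label{prop:obstruct}
Let $g\in\Diff(Y_m,\partial)$. Then $\Theta(g)=0$ in each of the following cases:
\begin{enumerate}
\item $g(H_i)$ is smoothly isotopic to $H_i$ for some $i$;
\item $m\ge2$ and $g(\Sigma^{\mathrm{std}})$ is smoothly isotopic to $\Sigma^{\mathrm{std}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
A small regular neighbourhood of $H_i$ in $S^4$ has boundary $S^1\times S^2$. Let $S_i$ be the non-separating sphere in this boundary. It is determined by $H_i$ up to isotopy in the link complement, and it represents $z_i\ne0$.

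In case (1), the sphere $g(S_i)$ is therefore isotopic to $S_i$ in $Y_m$. The orientations agree, since $g$ fixes $z_i$. Lemma~\ref{lem:vanish} applies.

In case (2), we may assume that $g$ preserves $\Sigma^{\mathrm{std}}$. It preserves both sides, since it fixes $\partial Y_m$. By Cerf's theorem \cite{Cerf}, we may assume that $g$ is the identity near $\Sigma^{\mathrm{std}}$. Then $g$ is a product of two diffeomorphisms supported on opposite sides. One fixes $S_1$ and the other fixes $S_2$, so both have $\Theta=0$.
\end{proof}

\section{Gluck twists and a diffeomorphism of $P$}\label{sec:seed}

Let $W=S^1\times S^3$. For a torus $T\subset W$, push a meridian of $T$ into the interior of the exterior. It inherits a flat framing from the boundary $3$-torus. Let $M(T)$ be the result of surgery on this circle in the exterior, with the \emph{other} framing. For a knot $K\subset S^3$, put
$$
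M_K=M(S^1\times K).
$$
Its boundary has coordinates $(s,\mu,\lambda)$, given by $S^1$ and the meridian and longitude of $K$. For the unknot $O$, interchanging $s$ and $\mu$ (and reversing $\lambda$) identifies $M_O$ with $P$.

We show that $M_J\cong P$ for certain non-trivial knots $J$. We convert a Gluck twist into a torus surgery, as Iwase does \cite{Iwase}, and combine this with an unknotting crossing, an idea which we take from Naylor and Schwartz \cite{NS}. Throughout, a \emph{tube} is an orientable ambient $1$-handle surgery. It is determined up to isotopy by the homotopy class of its core \cite{Boyle}.

\begin{lemma}\label{lem:tube}
Let $G,G'\subset W$ be obtained from tori $T,T'$ by adding tubes with belt circles $\alpha,\alpha'$. Suppose that a diffeomorphism $\chi$ of $W$ takes $(G,\alpha)$ to $(G',\alpha')$. Then there is a diffeomorphism $M(T)\to M(T')$. On the first homology of the boundary it preserves the meridian up to sign, and it takes the kernel of $H_1(\partial\nu T)\to H_1(W\setminus T)$ to the corresponding kernel for $T'$.
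\end{lemma}

\begin{proof}
Write $G=G_1\cup G_2$ as a union of two one-holed tori, with the tube in $G_2$. Compressing $G_2$ along $\alpha$ gives a disk $\delta$ with $T=G_1\cup\delta$.

The manifold $W\setminus\nu G_1$ is the exterior of $T$ with a $2$-handle attached along the flat meridian, and $\delta$ is the cocore of this handle. Attach a second $2$-handle along $\partial\delta$, with the framing given by $\delta$. The result is the flat-framed surgery on the meridian, and the belt sphere $S$ of this surgery is $\delta$ capped off by the new core. So $M(T)$ is the Gluck twist along $S$. Capping off $G_2$ in the same way gives a torus $\widehat G_2$, which is $S$ with a tube added.

Let $\alpha^+$ be the push-off of $\alpha$ that is null-homologous in $W\setminus G$. We claim that the Gluck twist along $S$ agrees, relative to the boundary, with the surgery on $\widehat G_2$ that kills $(\text{meridian})\pm\alpha^+$.

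Let $N$ be a regular neighbourhood of the union of $S$ and the core of the tube. The rotation of $S$ about the two feet of the tube extends to a semifree circle action on $N$. The sphere $S$ lies over an arc $a$ in the orbit space, with ends on the fixed set. If we form $\widehat G_2$ from a parallel copy of $S$, it lies over a circle $c$ disjoint from $a$, and $\alpha^+$ is an orbit. Each of the two operations cuts out the part of $N$ over a neighbourhood of $a$ or $c$ and reglues it by $p\mapsto u(p)\cdot p$. Here $u$ is an invariant circle-valued function of degree $\pm1$ on the meridian; for the Gluck twist the sign is immaterial.

In the orbit space there is an annulus bounded by $c$, $a$ and an arc in the fixed set. Collapsing a bicollar of this annulus gives a single function $u$ on the complement of $a\cup c$. It has degree $\pm1$ around both $a$ and $c$, and equals $1$ near $\partial N$. The map $p\mapsto u(p)\cdot p$ identifies the two reglued manifolds, which proves the claim.

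The framing of the second handle is the one for which $\widehat G_2$ has trivial normal bundle. So we have built $M(T)$ from $(W,G,G_2,\alpha)$ alone. Building $M(T')$ from $(W,G',\chi(G_2),\alpha')$ gives the required diffeomorphism. It agrees with $\chi$ on the normal circle bundle of $G_1$, which carries the first homology of the boundary. A curve there is null-homologous in $W\setminus T$ exactly when it is null-homologous in $W\setminus G$, and the last assertion follows.
\end{proof}

\begin{proposition}\label{prop:standard}
Let $J$ be a knot with unknotting number one and Arf invariant zero. Then there is a diffeomorphism $\psi\colon M_J\to M_O=P$ which is the identity in the boundary coordinates $(s,\mu,\lambda)$.
\end{proposition}

\begin{proof}
Let $L=L_1\cup L_2$ be the oriented smoothing of an unknotting crossing. Then $J$ and $O$ are obtained from $L$ by surgery along bands $b$ and $b'$. These bands have the same core and the same attaching arcs, and differ by a full twist. The skein relation gives
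$$
\mathrm{lk}(L_1,L_2)\equiv\mathrm{Arf}(J)=0\pmod2 .
$$

Write $S^1=I\cup I'$ as a union of two intervals. Let $G$ be obtained from $S^1\times L$ by surgery along the $3$-dimensional $1$-handle $I\times b$. Its cross-section is $J$ over the interior of $I$ and $L$ over the interior of $I'$. So $G$ is also $S^1\times J$ with a tube added along $I'\times b$, and this tube has belt circle
$$
\alpha=\partial(I'\times\text{core of }b).
$$
Define $G'$ and $\alpha'$ in the same way from $b'$.

The handles $I\times b$ and $I\times b'$ have the same core and attaching disks. The space of oriented $2$-planes in $\mathbb R^3$ is simply connected, so an ambient isotopy fixing $S^1\times L$ takes one handle to the other. It takes $G$ to $G'$. Let $\beta\subset G'$ be the belt circle of $I\times b'$. The image of $\alpha$ agrees with $\alpha'$ outside the annulus around $\beta$. Inside the annulus both curves consist of two spanning arcs, with the same pairs of endpoints. Hence the image of $\alpha$ differs from $\alpha'$ by a power of the Dehn twist $\tau_\beta$. To apply Lemma~\ref{lem:tube}, it is enough to extend $\tau_\beta$ over $(W,G')$.

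\smallskip
\emph{The curve $\beta$ bounds a disk in a handlebody with boundary $G'$.} Fix $s_0$ in the interior of $I'$, and let $x=\{s_0\}\times L_1$. This is a non-separating curve in a one-holed torus bounded by $\beta$. It consists of an arc $y\subset\{s_0\}\times O$ and an arc running once over the tube along $I'\times b'$.

Let $D$ be a disk bounded by $O$, and let $y^-$ be the arc $y$ pushed into $\{s_0\}\times D$. Both $y^-$ and the core of the tube lie in the level $s_0$, and $\pi_1(W\setminus S^1\times O)=\mathbb Z^2$. So these two arcs differ by a power of the meridian. That difference is removed by rotating the normal disks of $S^1\times O$ near one foot. After an isotopy fixing $S^1\times O$ pointwise, we may therefore assume that $G'$ bounds the genus two handlebody
$$
H=(S^1\times D)\setminus\nu(y^-).
$$
The curve $x$ has become $\tau_{\alpha'}^n(x_0)$ for some $n$, where $x_0$ bounds the disk in $H$ between $y$ and $y^-$.

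To find the parity of $n$ we use the Rochlin quadratic form $q$ of $G'$ \cite{FK}. For a curve in $G'$ bounding an oriented surface in $W$, this is the number of interior intersections of the surface with $G'$, plus the obstruction to extending the normal field of the curve in $G'$ over the surface, modulo $2$. The compressing disks give $q(x_0)=q(\alpha')=0$, so $q(x)\equiv n$. In the original position we can use a Seifert surface for $L_1$ in the level $s_0$, over which the normal field $\partial_s$ extends. This gives $q(x)\equiv\mathrm{lk}(L_1,L_2)\equiv0$.

So $n$ is even. An even number of twists of a tube is realized by an isotopy, as $\pi_1SO(3)=\mathbb Z/2$. We may thus take $n=0$. Now $x$ bounds a disk in $H$, and so does $\beta$, which is a band sum of two parallel copies of $x$.

\smallskip
\emph{The twist $\tau_\beta$ extends.} It extends over $H$ as the twist along this separating disk. Choose a spine of $H$ consisting of two circles and an edge that crosses the disk along the axis of the twist. The twist fixes the spine and changes its framing only along that edge, which lies in no cycle. So the inclusion of $H$ and its composite with the twist induce homotopic maps from the spine to the frame bundle of $W$. By general position and uniqueness of tubular neighbourhoods, these two embeddings of $H$ are isotopic. Isotopy extension gives the required diffeomorphism of $(W,G')$.

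\smallskip
Lemma~\ref{lem:tube} now gives a diffeomorphism $M_J\to M_O$ acting on the boundary by
$$
\mu\mapsto\pm\mu,\qquad\lambda\mapsto\pm\lambda,\qquad s\mapsto\pm s+p\mu+p'\lambda .
$$
Every such map is induced by a diffeomorphism of $S^1\times E_O=S^1\times S^1\times D^2$ which preserves the circle $\{0\}\times S^1\times\{0\}$ and each of its two framings. So it is induced by a diffeomorphism of $M_O$. Composing with the inverse, we make the action on $H_1(T^3)$ trivial. The boundary map is then isotopic to the identity.
\end{proof}

We now take $J=8_9$, the two-bridge knot $25/7$. It has unknotting number one and is fully amphichiral. Its Alexander polynomial is
$$
\Delta_J=-t^3+3t^2-5t+7-5t^{-1}+3t^{-2}-t^{-3}.
$$
Its determinant is $25\equiv1\pmod 8$, so its Arf invariant vanishes. As in \cite{Rub1,BK}, we compare two reflections that come from two decompositions of one manifold.

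\begin{proposition}\label{prop:seed}
There is a diffeomorphism $f_0\in\Diff(P,\partial)$ with $\mathrm{coeff}_{t^3}\,\Theta(f_0)=1$.
\end{proposition}

\begin{proof}
Let $K$ be $J$ or $O$. By amphichirality, $E_K$ has an orientation-reversing diffeomorphism $h_K$ given by $(\mu,\lambda)\mapsto(-\mu,\lambda)$ on a collar of the boundary. The map $(s,p)\mapsto(-s,h_K(p))$ preserves the orientation of $S^1\times E_K$.

Place the surgery circle $\gamma$ in the collar, at $s=\lambda=0$. The twisted framing is given by the collar coordinate and $v=(\lambda+is)e^{-i\mu}$. In these coordinates our map is $(\mu,v)\mapsto(-\mu,\bar v)$. It therefore extends to a diffeomorphism $\rho_K$ of $M_K$, which preserves the belt sphere $S$ and reverses its orientation. On the boundary both $\rho_J$ and $\rho_O$ equal $(s,\mu,\lambda)\mapsto(-s,-\mu,\lambda)$. Set
$$
f_0=\psi\rho_J\psi^{-1}\rho_O^{-1}\in\Diff(P,\partial).
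$$

The fibrewise inversion of the elliptic fibration extends $\rho_K$ to a diffeomorphism $\widehat\rho_K$ of $M_K\cup\Omega$ which fixes the fibre class $t$. Let $\s$ be the spin$^c$ structure whose first Chern class is dual to six times the fibre. Since $\psi$ identifies $M_J\cup\Omega$ with $X_1$,
\begin{equation}\label{eq:sum}
\mathrm{coeff}_{t^3}\,\Theta(f_0)=\FSW(\widehat\rho_J,\s)+\FSW(\widehat\rho_O,\s).
\end{equation}

The manifold $M_K\cup\Omega$ is obtained by surgery on $\gamma$ from the simply connected knot surgery manifold $K3_K=(S^1\times E_K)\cup\Omega$. The fibre class is primitive, so $\gamma$ bounds an embedded disk with intersection number zero with a fibre in $\Omega$. As $X_1$ is spin, this disk gives a decomposition
$$
M_K\cup\Omega=K3_K\,\#\,(S^2\times S^2),
$$
in which $S=S^2\times\{pt\}$ and the fibre class lies in the first summand.

Let $r$ be the connected sum of the identity of $K3_K$ with a reflection in each factor of $S^2\times S^2$, chosen to preserve $S$. The gluing formula of Baraglia and Konno \cite[Theorem 9.2]{BK} gives
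$$
\FSW(r,\s)=\SW(K3_K,\s)\pmod 2 .
$$
By Fintushel and Stern \cite{FS}, the right-hand side is the coefficient of $t^3$ in $\Delta_K$. The composite $\widehat\rho_Kr^{-1}$ preserves $S$ with its orientation, so Lemma~\ref{lem:vanish} gives $\FSW(\widehat\rho_K,\s)=\FSW(r,\s)$. Hence \eqref{eq:sum} equals $1+0$.
\end{proof}

\section{Satellites and a product formula}\label{sec:sat}

There is no reason for $f_0$ to be topologically trivial. We will correct this by pushing it forward along suitable embeddings.

\begin{definition}[Patterns]\label{def:pattern}
A link $L=C_0\cup C_1\cup\dots\cup C_m\subset S^3$ is a \emph{pattern} if
\begin{enumerate}
\item $C=C_1\cup\dots\cup C_m$ is an unlink and $C_0$ is null-homotopic in $E_C$;
\item for each $i\ge1$, the knot $C_0$ lies in a ball disjoint from $C\setminus C_i$;
\item the multivariable Alexander polynomial of $L$ is non-zero modulo $2$.
\end{enumerate}
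\end{definition}

\begin{lemma}\label{lem:pattern}
Patterns exist for every $m\ge1$. The Whitehead link is a pattern for $m=1$.
\end{lemma}

\begin{proof}
The Whitehead link satisfies (1) and (2), and has Alexander polynomial $(1-x_0)(1-x_1)$.

In general, start with the closure of the trivial braid on $m+1$ strands, with exterior $E$ and meridians $x_0,\dots,x_m$. For $1\le j\le m$, let $w_j$ be the iterated commutator of $[x_0,x_j]$ with the remaining $x_i$, each taken once. Choose $m$ disjoint blocks of the braid. In the $j$th block add a strand which winds around the others along $w_j$, and close it up beside the block to an unknot $c_j$. Let $L\subset S^3$ be the image of the original link after $+1$-surgery on all the $c_j$.

If any one original component is deleted, every $w_j$ becomes trivial. The $c_j$ then lie in disjoint balls that miss the other components. Deleting $C_i$ with $i\ge1$ gives (2). Deleting $C_0$ gives (1), because a modification inside balls in $E_C$ does not change the homotopy class of $C_0$.

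For (3), use homology with twisted coefficients in the field $\Bbbk=\F(x_0,\dots,x_m)$. The classes $[x_0,x_j]$ form a basis of $H_1(E;\Bbbk)$. The class of $c_j$ is $\prod_{i\ne0,j}(1+x_i)$ times that of $[x_0,x_j]$, up to a unit, so the $c_j$ also form a basis. Let $E'=E\setminus\bigcup\nu c_j$. As $\partial E$ is $\Bbbk$-acyclic, duality shows that $H_2(E;\Bbbk)\to H_2(E,E';\Bbbk)$ is onto. Hence $H_1(E';\Bbbk)\cong H_1(E;\Bbbk)$, and the surgeries kill a basis. So $H_1(E_L;\Bbbk)=0$, which is equivalent to (3).
\end{proof}

Fix a pattern $L$. Recall that $P$ is obtained from $S^1\times S^1\times D^2$ by twisted surgery on $S^1\times\{0\}\times\{0\}$. Use the Seifert framing to identify $\nu C_0$ with $S^1\times D^2$. For $k\ge1$, define
$$
e_k\colon S^1\times S^1\times D^2\to S^1\times\nu C_0\subset S^1\times E_C,\qquad
e_k(\theta,\varphi,w)=(\theta,\ \theta+\varphi,\ e^{\pm ik\theta}w),
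$$
where the sign is fixed in Lemma~\ref{lem:j}.

The image $\gamma$ of the surgery circle is independent of $k$. By Definition~\ref{def:pattern}(1) it is homotopic to $\sigma$, so we can fix an ambient isotopy of $S^1\times E_C$, relative to the boundary, that takes $\gamma$ to $\sigma$. Increasing $k$ by one changes the framing of $\gamma$. So for all $k$ of one parity, the twisted framing is carried to the twisted framing. We call these $k$ \emph{admissible}. For them we obtain an orientation-preserving embedding
$$
j_k\colon P\to\operatorname{int}Y_m\qquad\text{with complement}\qquad S^1\times E_L .
$$

\begin{lemma}\label{lem:j}
The embedding $j_k$ has the following properties.
\begin{enumerate}
\item It induces the trivial map on $\pi_1$.
\item On $H_2$ it sends $z\mapsto z$ and $t\mapsto z^k$, for a suitable choice of the sign in $e_k$. Moreover $[S^1\times\mu_0]=z^{\pm1}$ in $H_2(Y_m)$.
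\item If $m\ge2$ and any $T_i$ is filled back in, then $j_k(P)$ can be moved off the remaining solid tori by an ambient isotopy of the new exterior, relative to its boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\pi_1P=\mathbb Z$ is generated by the $\varphi$-circle. This circle maps to $C_0$, which gives (1).

The torus $\{pt\}\times\partial\nu C_0$ is homologous to $\{pt\}\times\partial E_C$ through $E_L$, so $z\mapsto z$. The torus $t$ maps to $S^1\times\lambda_0$ plus $\pm k$ copies of $\partial\nu C_0$, and $\lambda_0$ bounds in $E_L$. The torus spanned by $\theta$ and $\partial D^2$ is null-homologous in $P$, and it maps to $S^1\times\mu_0$ plus $\pm1$ copy of $\partial\nu C_0$. This proves (2).

For (3), let $B$ be a ball as in Definition~\ref{def:pattern}(2). Then $S^1\times B$ is a tubular neighbourhood of $\gamma$ containing the image of $e_k$. Our fixed isotopy carries it to a tubular neighbourhood of $\sigma$. This can be shrunk, relative to the surgery region, until it misses the solid tori.
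\end{proof}

Let $\Delta_L\in\F[H_2(Y_m)]$ be the Alexander polynomial of $L$ evaluated on the classes $[S^1\times\mu_i]$, for $0\le i\le m$. These are the independent classes $z^{\pm1},t_1,\dots,t_m$, so $\Delta_L\ne0$. Write $\doteq$ for equality up to a monomial, and $j_{k*}f$ for the extension of $j_kfj_k^{-1}$ by the identity.

The next proposition is a one-parameter version of Taubes's product formula \cite{Taubes}. Lin \cite{Lin} has a gluing theorem for families along any $3$-manifold, but it sums over the spin$^c$ structures that we need to keep apart.

\begin{proposition}\label{prop:product}
For $f\in\Diff(P,\partial)$, write $\Theta(f)=\Theta(f)(z,t)$. For every admissible $k$,
\begin{equation}\label{eq:product}
(1+z^k)\,\Theta(j_{k*}f)\ \doteq\ \Theta(f)(z,z^k)\cdot\Delta_L\cdot\prod_{i=1}^m(1+t_i).
\end{equation}
\end{proposition}

\begin{proof}
Write $X_m=P\cup_{T^3}N$ using $j_k$, and write $X_1=P\cup_{T^3}\Omega_+$. Let $\Omega_-$ be a copy of $\Omega$ glued to $N$ in place of $P$, with fibre $S^1\times\mu_0$ and meridian $\lambda_0$. We compare the four closed manifolds formed from a left piece $P$ or $\Omega_-$ and a right piece $N$ or $\Omega_+$.

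Let $\mathcal H$ be the sum of the groups $H_2(\,\cdot\,;\mathbb Q)$ of the four pieces, amalgamated over $H_2(T^3;\mathbb Q)$. Choose a real cohomology class on $X_m$ which is non-zero on $z$, and extend its restriction to $T^3$ over $\Omega_\pm$. This gives a linear function $\varpi$ on $\mathcal H$. Let $\Lambda$ be the Novikov completion of $\F[\mathcal H]$ with respect to $\varpi$, in the direction of increasing energy.

Give each piece a flat cylindrical end, and perturb the equations by a closed form representing $\varpi$ which is constant on the end. We consider only spin$^c$ structures with $c_1=0$ on $T^3$. The perturbed equations on $T^3$ then have exactly one solution $\mathfrak a$ up to gauge. It is non-degenerate and its spinor is nowhere zero \cite[Section 3]{Taubes}.

We use the transversality, compactness and gluing theorems for families of data that are constant on the ends \cite[Section 24]{KM}. For non-exact perturbations these hold under a bound on the perturbed energy \cite[Section 29]{KM}. Fix a small generic translation-invariant perturbation on $\mathbb R\times T^3$. Since $c_1=0$, every moduli space of trajectories from $\mathfrak a$ to $\mathfrak a$ has dimension zero. Translation acts freely on non-constant trajectories, so there are none.

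A finite energy solution on a piece converges to $\mathfrak a$ and so is irreducible. It has a relative first Chern class, and we record half of its Poincar\'e dual in $\mathcal H$. Choose generic data on $\Omega_-$, $\Omega_+$ and $N$. Counting the zero-dimensional moduli spaces with these weights gives series $a_-$, $a_+$ and $n$. On $P$, choose a generic path from generic data to their pullback under $f$, constant on the end. Counting the zero-dimensional parametrized moduli spaces gives a series $\vartheta$.

Up to a bounded error, the energy of a solution is an affine function of the value of $\varpi$ on its class. No trajectories can break off. So each count is finite below any energy bound, and all four series lie in $\Lambda$.

Now join a left and a right piece by a long neck. Fix a spin$^c$ structure for which the moduli space, parametrized if the left piece is $P$, has dimension zero. The energy is bounded independently of the neck length. Solutions therefore converge to pairs of solutions on the two pieces. Dimensions add at the irreducible point $\mathfrak a$, so both members of a pair lie in zero-dimensional moduli spaces. Conversely, each such pair glues to exactly one solution when the neck is long. The same dimension count shows that there are no solutions at the ends of the path.

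It follows that $\vartheta n$ and $\vartheta a_+$ are the images in $\F[\mathcal H]$ of the generating polynomials of $\FSW(j_{k*}f,\cdot)$ on $X_m$ and of $\FSW(f,\cdot)$ on $X_1$. Likewise $a_-n$ and $a_-a_+$ are the images of the ordinary Seiberg--Witten polynomials of $\Omega_-\cup N$ and $\Omega_-\cup\Omega_+$.

The link surgery formula \cite[Section 3]{FS} computes the first of these two polynomials. Taubes's formula \cite{Taubes}, in which each copy of $\Omega$ contributes the factor $1+[F]$ up to a monomial, computes the second. By Lemma~\ref{lem:j}(2), they give
$$
a_-n\doteq(1+z)\,\Delta_L\prod_{i=1}^m(1+t_i),\qquad a_-a_+\doteq(1+z)(1+z^k).
$$
Substitute these in the identity $(\vartheta n)(a_-a_+)=(\vartheta a_+)(a_-n)$, and cancel $1+z$ in the domain $\F[\mathcal H]$.

Finally, keep only the terms lying in $H_2(Y_m;\mathbb Q)$. Since $H_2(T^3)$ injects into $H_2(\Omega_\pm)$, the subspace $H_2(P)+H_2(N)$ of $H_2(X_m;\mathbb Q)$ embeds in $\mathcal H$. A class of $H_2(P)+H_2(\Omega_+)$ maps into this subspace only if it lies in $H_2(P;\mathbb Q)$. So the terms that remain of $\vartheta n$ and $\vartheta a_+$ are $\Theta(j_{k*}f)$ and $\Theta(f)(z,z^k)$, respectively.
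\end{proof}

\section{Topological isotopy in open $4$-manifolds}\label{sec:top}

The \emph{variation} of $f\in\Diff(K,\partial)$ is the homomorphism
$$
\mathrm{var}_f\colon H_2(K,\partial K)\to H_2(K),\qquad [x]\mapsto[x-f(x)].
$$
The isotopy theorem of Perron and Quinn \cite{Perron,Quinn,GGHKP} is stated for compact simply connected manifolds. We need it in an open manifold, where the support of $f$ need not lie in any compact simply connected submanifold.

\begin{theorem}\label{thm:open}
Let $M$ be a simply connected smooth spin $4$-manifold without boundary, possibly non-compact. Let $K\subset M$ be a compact connected submanifold of codimension zero, such that $\partial K$ is connected and $\pi_1\partial K\to\pi_1K$ is onto. If $f\in\Diff(K,\partial)$ has $\mathrm{var}_f=0$, then $f$ is isotopic to the identity through homeomorphisms of $M$ supported in a fixed compact set.
\end{theorem}

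We use three known results.
\begin{enumerate}
\item[(T1)] A diffeomorphism of a compact simply connected $4$-manifold with connected non-empty boundary, which fixes the boundary and has zero variation, is smoothly isotopic to the identity relative to the boundary after connected sum with copies of $S^2\times S^2$ \cite[Theorem 3.7]{Saeki}, \cite[Theorem B]{OP}.
\item[(T2)] A homeomorphism between the boundaries of two compact contractible topological $4$-manifolds extends to a homeomorphism \cite{FQ}. The extension is unique up to isotopy relative to the boundary \cite{Perron,Quinn,GGHKP,OP}.
\item[(T3)] Let $E$ be a simply connected spin topological $4$-manifold. Suppose that disjoint circles $c_i\subset\partial E$ have algebraically dual closed surfaces in $\partial E$. Then the $c_i$ bound disjoint locally flat disks in $E$, inducing any given framings compatible with the spin structure.
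\end{enumerate}
Statement (T3) is the disk embedding theorem \cite[Theorem 5.1A]{FQ}. Indeed, the dual surfaces are homologous to framed immersed spheres, and these have zero intersection numbers because they come from the boundary.

Our proof uses Quinn's arc condition \cite{Quinn}, the engulfing of Whitney disks as in \cite{KMPW}, and the idea of comparing two systems of Whitney disks through intermediate topological ones as in \cite{GGHKP}.

Let $V$ be a simply connected smooth spin $4$-manifold. Let $A=A_1\sqcup\dots\sqcup A_r$ and $B=B_1\sqcup\dots\sqcup B_r$ be systems of embedded spheres with trivial normal bundles and $A_i\cdot B_j=\delta_{ij}$. A neighbourhood of $A\cup B$ \emph{carries} a homeomorphism $V_A\to V_B$ if the homeomorphism is the identity outside it.

A \emph{core} is a compact topological submanifold $Q$ with $A\cup B$ in its interior, such that $Q_A$ and $Q_B$ are contractible. By (T2), a core carries a homeomorphism
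$$
\phi_Q\colon V_A\to V_B,
$$
which is unique up to isotopy. In this section all isotopies have compact support, and a set lies \emph{in} a core if it lies in its interior.

Suppose that $A$ and $B$ are transverse, and let $E$ be the exterior of $A\cup B$. A \emph{Whitney system} $\cW$ is a set of disjoint, framed, locally flat Whitney disks, smooth near their boundaries and with interiors off $A\cup B$, which pair all the intersection points except one in each $A_i\cap B_i$. A neighbourhood of $A\cup B\cup\cW$ is also a neighbourhood of a geometrically dual system of spheres together with some arcs. Hence $E\setminus\cW$ is simply connected, and so is the complement in $E$ of any subset of $\cW$.

Let $\cW^{\le}$ and $\cW^{\ge}$ be the sets of disks that pair points of $A_i\cap B_j$ with $i\le j$ and $i\ge j$, respectively. After the Whitney moves along $\cW^\le$, the sphere $A_i$ meets $B_i$ once and misses $B_j$ for $j>i$. The handles of the cobordism from $V_A$ to $V_B$ with middle level $V$ then cancel one pair at a time. So every neighbourhood of $A\cup B\cup\cW^\le$ carries a homeomorphism, and similarly for $\cW^\ge$. By (T2),
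\begin{equation}\label{eq:half}
\phi_Q\simeq\phi_{Q'}\quad\text{if the cores $Q,Q'$ both contain $\cW^\le$, or both contain $\cW^\ge$.}
\end{equation}

To a set $\cD$ of Whitney disks we associate a graph. Its vertices are the points of $A\cap B$, and each disk gives an edge between the two points that it pairs.

\begin{lemma}\label{lem:engulf}
Suppose that $A\cup B$ is connected. Let $\cD$ be a finite set of embedded Whitney disks which meet one another transversely in the interior of $E$ and are disjoint in $\partial E$. Suppose that $\cD$ contains $\cW^\le$ for some Whitney system $\cW$, that its graph is a forest, and that $E\setminus\cD$ is simply connected. Then $\cD$ lies in a core.
\end{lemma}

\begin{proof}
Let $R$ be the union of a regular neighbourhood of $A\cup B$ and tubular neighbourhoods of the disks. Up to homotopy, $A\cup B$ consists of $2r$ spheres joined by one edge for each intersection point. Each disk is attached along a loop that runs over two of these edges. By the forest condition, the disks cancel against such edges one at a time, starting from the leaves. Intersections between disks only add circles. Thus $\pi_1R$ is free, $H_2(R)$ is free on the $A_i$ and $B_i$, and $H_3(R)=0$.

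Represent a free basis of $\pi_1R$ by disjoint circles in $\partial R$. The dual basis of $H^1(R)$ gives dual surfaces in $\partial R$. Since $V\setminus\operatorname{int}R$ is simply connected, (T3) provides $2$-handles in $V$ attached along these circles. Let $Q$ be their union with $R$. It is simply connected, and its reduced homology is free on the $A_i$ and $B_i$.

The triangular intersection pattern obtained from $\cW^\le$ shows, by induction on the index, that the meridians of $A$ are trivial in $Q\setminus A$ and that those of $B$ are trivial in $Q\setminus B$. So $Q_A$ and $Q_B$ are simply connected and acyclic.
\end{proof}

In particular, if $A\cup B$ is connected, every Whitney system $\cW$ lies in a core $Q$. By \eqref{eq:half}, the isotopy class $\phi(\cW)\coloneqq[\phi_Q]$ depends only on $\cW$. It is unchanged by a small perturbation of $\cW$, and by an isotopy of $\cW$ supported in the interior of $E$.

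\begin{lemma}\label{lem:indep}
Suppose that $A\cup B$ is connected and that each $A_i\cap B_i$ has an even number of positive points. Then $\phi(\cW)=\phi(\cW')$ for any two Whitney systems $\cW$ and $\cW'$.
\end{lemma}

\begin{proof}
First, any subset $\mathcal C\subset\cW'$ extends to a Whitney system with any prescribed pairing of the remaining points. To see this, choose disjoint Whitney arcs for the new pairs, missing those of $\mathcal C$. Push the Whitney circles to the boundary of the simply connected manifold $E\setminus\nu\mathcal C$. After a boundary twist if necessary, each Whitney framing is compatible with the spin structure. The Clifford tori at the newly paired positive points are dual to these circles, so (T3) applies.

Suppose that $A_i\cap B_i$ has $p$ positive points. Add one dummy negative point, so that pairings become bijections from negative to positive points. Call two pairings \emph{adjacent} if they differ by a $p$-cycle. The union of their graphs on $A_i\cap B_i$ is then a single path. As $p$ is even, the $p$-cycles generate the symmetric group. So the pairings of $\cW$ and $\cW'$ on $A_i\cap B_i$ are joined by a chain of adjacent pairings, of some length $n_i\ge1$.

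Let $n=\max n_i$. Choose Whitney systems $\cW=\cW_0,\cW_1,\dots,\cW_n=\cW'$ as follows. On $A_i\cap B_i$, the system $\cW_s$ realizes the $s$th pairing of the chain if $s<n_i$, and uses the disks of $\cW'$ if $s\ge n_i$. It suffices to show that $\phi(\cW_s)=\phi(\cW_{s+1})$.

Let $\mathcal C$ consist of the disks of $\cW'$ on the sets $A_i\cap B_i$ with $n_i\le s$. Write
$$
\cW_s^\le=\mathcal C\sqcup\cD',\qquad\cW_{s+1}^\ge=\mathcal C\sqcup\cD'',\qquad\cD=\mathcal C\cup\cD'\cup\cD'',
$$
and put $\cD'$ and $\cD''$ in general position \cite{FQ}. On each $A_i\cap B_j$ the graph of $\cD$ is a matching or a path, so it is a forest.

Let $\Gamma=\pi_1(E\setminus\cD)$. Forgetting either $\cD'$ or $\cD''$ leaves a simply connected complement. So $\Gamma$ is normally generated by the meridians of $\cD'$, and also by those of $\cD''$. The Clifford torus at a vertex shows that a signed sum of the meridians of the edges at that vertex is null-homologous. Working inwards from the leaves, we see that all the meridians are null-homologous. Thus $\Gamma$ is perfect.

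Each of the finitely many meridians of $\cD'$ is therefore a product of conjugates of commutators $[x,y]^{\pm1}$, where $x$ is conjugate to a meridian of $\cD'$ and $y$ to a meridian of $\cD''$. A finger move of $\cD''$ through $\cD'$ along a suitable arc adds the relation $[x,y]=1$. So finitely many finger moves make $E\setminus\cD$ simply connected. They change $\cW_{s+1}$ only by an isotopy in the interior of $E$.

By Lemma~\ref{lem:engulf}, one core now contains both $\cW_s^\le$ and $\cW_{s+1}^\ge$. The result follows from \eqref{eq:half}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
We may assume that $f$ is the identity on a collar of $\partial K$. Choose circles in the collar which normally generate $\pi_1K$. Do surgery on them, with the framings over which the spin structure extends. This makes $K$ simply connected, and the extension of $f$ still has zero variation. By (T1), after further surgeries on trivial circles in the collar, this extension is smoothly isotopic to the identity.

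Let $V$ be the result of all these surgeries on $M$, and let $A$ be the system of belt spheres, so that $V_A=M$. The circles are null-homotopic in $M$, so $V\cong M\#r(S^2\times S^2)$ and $A$ has a geometrically dual system $B$. We have a compactly supported smooth isotopy $\Phi_u$ of $V$, with $\Phi_0=\mathrm{Id}$ and with $\Phi_1$ the extension of $f$. Put $A^u=\Phi_u(A)$, and let $\overline\Phi_u\colon V_A\to V_{A^u}$ be the induced map. Then $A^1=A$ and $\overline\Phi_1=f$.

Suppose that $Q$ is a core for $(A^{u_0},B)$, and that $A^u$ stays in $Q$ for $u$ in an interval containing $u_0$. Extend the motion of a neighbourhood of $A^u$ to an isotopy supported in $Q$. This shows that $Q$ is a core for each $(A^u,B)$. The new isotopy differs from $\Phi_u\Phi_{u_0}^{-1}$ by an isotopy that fixes a neighbourhood of $A^{u_0}$. Hence
\begin{equation}\label{eq:constant}
\text{the isotopy class of }\ \phi_Q\circ\overline\Phi_u\colon V_A\to V_B\ \text{ is constant on the interval.}
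\end{equation}

Deform $\Phi_u$, relative to its ends, into finger--Whitney form \cite[Section 4]{Quinn}; see also \cite{GGHKP,KMPW}. This uses only general position for arcs. There are then times $0<a<b<1$ with the following properties. On $[0,a]$ the spheres perform finger moves through $B$ along disjoint arcs. On $[a,b]$ they stay transverse to $B$. On $[b,1]$ they perform the reverse of a set of finger moves. By inserting finger moves which are later undone, we arrange that the hypotheses of Lemma~\ref{lem:indep} hold on $[a,b]$.

A neighbourhood of $A\cup B$, made connected by adding arcs, is a punctured $\#r(S^2\times S^2)$ and hence a core. Since $V\setminus(A\cup B)$ is simply connected, this core can be isotoped relative to $A\cup B$ to contain any given finger arcs. We obtain a core $Q^-$ containing $A^u$ for $u\le a$, and a core $Q^+$ containing $A^u$ for $u\ge b$. They contain the Whitney systems that undo the finger moves, for $(A^a,B)$ and $(A^b,B)$ respectively.

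For $u\in[a,b]$, the pair $(A^u,B)$ has a Whitney system. Let $\phi_u$ be its class, which by Lemma~\ref{lem:indep} does not depend on the system. A core containing a Whitney system at one time contains one at all nearby times. By \eqref{eq:constant}, the class $\phi_u\circ\overline\Phi_u$ is locally constant, hence constant, on $[a,b]$. Applying \eqref{eq:constant} on the two outer intervals as well, we obtain
$$
\phi_{Q^-}\simeq\phi_{Q^+}\circ f\colon V_A\to V_B .
$$
For the pair $(A,B)$ the empty set is a Whitney system, so \eqref{eq:half} gives $\phi_{Q^-}\simeq\phi_{Q^+}$. Therefore $f\simeq\mathrm{Id}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

Start with $P_0=P$ and the diffeomorphism $f_0$ of Proposition~\ref{prop:seed}. Suppose that we have a copy $P_n$ of $P$ and $f_n\in\Diff(P_n,\partial)$ with $\Theta(f_n)\ne0$. Take the Whitehead link as the pattern, and choose an admissible $k$ so large that $\Theta(f_n)(z,z^k)\ne0$. Use $j_k$ to embed $P_n$ in the interior of a new copy $P_{n+1}$ of $P$, and let $f_{n+1}=j_{k*}f_n$.

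Here $\Delta_L\doteq(1+z)(1+t)$. So \eqref{eq:product} gives
\begin{equation}\label{eq:shape}
\Theta(f_{n+1})\doteq p_{n+1}(z)\,(1+t)^2
\end{equation}
for a non-zero Laurent polynomial $p_{n+1}$, and the construction continues.

The union $M=\bigcup_nP_n$ is a smooth $4$-manifold without boundary. It is simply connected by Lemma~\ref{lem:j}(1). Each of its compact subsets embeds in $S^4$, so $w_2$ vanishes on every homology class and $M$ is spin.

We check that $f_1$ has zero variation. Consider the bilinear form $v(x,y)=\mathrm{var}_{f_0}(x)\cdot y$ on $H_2(P_0,\partial)$. Since $f_0$ preserves intersection numbers,
$$
v(x,y)+v(y,x)=\mathrm{var}_{f_0}(x)\cdot\mathrm{var}_{f_0}(y)=0 .
$$
The corresponding form for $f_1$ is the pullback of $v$ under the transpose of $H_2(P_0)\to H_2(P_1)$. This map has rank one by Lemma~\ref{lem:j}(2), and a skew form vanishes on a subgroup of rank one. As $H_2(P_1)$ is free, $\mathrm{var}_{f_1}=0$.

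Theorem~\ref{thm:open}, with $K=P_1$, gives a topological isotopy from $f_1$ to the identity that is supported in the interior of some $P_N$, with $N\ge1$. So
$$
f\coloneqq f_N\in\Diff(P,\partial)
$$
is topologically isotopic to the identity relative to the boundary.

Now fix $m\ge1$ and a pattern $L$ with $m+1$ components, as in Lemma~\ref{lem:pattern}. For every admissible $k$, set
$$
g_k=j_{k*}f\in\Diff(Y_m,\partial).
$$
Each $g_k$ is topologically isotopic to the identity relative to the boundary. By \eqref{eq:product} and \eqref{eq:shape},
$$
\Theta(g_k)\doteq(1+z^k)\,p_N(z)\,\Delta_L\prod_{i=1}^m(1+t_i).
$$
All the factors are non-zero, and only the first depends on $k$. The difference between the largest and smallest exponents of $z_1$ in $\Theta(g_k)$ is therefore $k$ plus a constant. So the $\Theta(g_k)$ are pairwise distinct.

Thus $\Theta$ maps the kernel of $\pi_0\Diff(Y_m,\partial)\to\pi_0\Homeo(Y_m,\partial)$ onto an infinite vector space over $\F$, and this kernel is not finitely generated. \qed

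\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

Extend each $g_k$ over $S^4$ by the identity. The topological isotopies of Theorem~\ref{thm:A} fix a neighbourhood of $U_m$. They take $g_k(H^{\mathrm{std}})$ to $H^{\mathrm{std}}$, and $g_k(\Sigma^{\mathrm{std}})$ to $\Sigma^{\mathrm{std}}$.

Suppose that $g_k(H^{\mathrm{std}})$ is smoothly isotopic to $g_l(H^{\mathrm{std}})$. Then $g_l^{-1}g_k(H_1)$ is smoothly isotopic to $H_1$. Proposition~\ref{prop:obstruct}(1) gives $\Theta(g_k)=\Theta(g_l)$, so $k=l$. For the splitting spheres, the same argument applies with Proposition~\ref{prop:obstruct}(2).

Finally, let $m\ge2$ and delete $H_i$ together with $T_i$. By Lemma~\ref{lem:j}(3), an ambient isotopy of the new exterior moves the support of $g_k$ off the remaining solid tori. Conjugating by this isotopy deforms $g_k$, smoothly and relative to the boundary, to a diffeomorphism that fixes them. Hence $g_k(H^{\mathrm{std}}\setminus H_i)$ is smoothly isotopic to $H^{\mathrm{std}}\setminus H_i$ relative to the boundary, and the collections are Brunnian. \qed

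\end{document}
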